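\documentclass{amsart}
\usepackage{amssymb}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{coro}[intro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Novikov--Shubin invariants and parabolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positivity part of the Lott--L\"uck conjecture on Novikov--Shubin invariants for compact
K\"ahler manifolds whose K\"ahler form has a primitive of linear growth on the universal covering. In
nonpositive curvature we obtain the optimal lower bound. We also treat a class of quasi-projective
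varieties, which gives positivity for complements of hyperplane arrangements, for mapping class groups
and for arithmetic groups of Hermitian type.
\end{abstract}
\maketitle

\section{Introduction}

Let $M\to X$ be a Galois covering, with group $\Gamma$, of a compact Riemannian manifold. Let
$N_k(\lambda)$ be the von Neumann dimension of the spectral subspace of the Laplacian on $k$-forms of
$M$ for the interval $[0,\lambda]$. Then $N_k(0)$ is the $k$-th $L^2$-Betti number, and the
Novikov--Shubin invariant is
$$\alpha_k=\liminf_{\lambda\to0^+}\frac{\log\big(N_k(\lambda)-N_k(0)\big)}{\log\sqrt\lambda}\in[0,\infty].$$
For the universal covering of a torus of real dimension $d$, for example, $\alpha_k=d$.

By a theorem of M.~Gromov and M.~Shubin \cite{GS}, these numbers are homotopy invariants. They are
infinite when $\Gamma$ is finite. When $\Gamma$ is infinite, two questions arise:
\begin{itemize}
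\item[i)] For which manifolds are the $\alpha_k$ positive?
\item[ii)] Which lower bounds does the geometry then impose?
\end{itemize}
J.~Lott and W.~L\"uck conjectured that the invariants of a universal covering are always positive, and
rational when finite \cite{LL}. Positivity fails in this generality, by the examples of
\L.~Grabowski \cite{Gra}. It is known for abelian and free groups, for $3$-manifolds and for compact
locally symmetric spaces (see \cite{Lo,Sa,LL,Ol} and \cite[Chapter 2]{Lu}). To our knowledge it has
remained open for manifolds of nonpositive curvature, even K\"ahler ones. We prove the following two
results.

\begin{theo}\label{A}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ and $M\to X$ a Galois covering.
Suppose that on $M$ we have $\omega=d\beta$ with $|\beta|\le a\,d(o,\cdot)+b$, for a point $o$ and
constants $a,b>0$. Then, in every degree,
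$$\alpha_k\ge \frac{\max(1,|n-k|)}{a}>0 .$$
Such a primitive exists on the universal covering whenever $X$ is aspherical and $\pi_1(X)$ has at most
quadratic Dehn function.
\end{theo}

This covers the aspherical compact K\"ahler manifolds whose fundamental group is CAT(0) or automatic,
and in particular those homotopy equivalent to a closed manifold of nonpositive curvature. When the
nonpositively curved metric is itself K\"ahler, we can answer the second question.

\begin{theo}\label{B}
Let $X$ be a compact K\"ahler manifold of complex dimension $n$, and $f:X\to Y$ a holomorphic map with
finite fibres to a complete K\"ahler manifold of nonpositive sectional curvature. For every Galois
covering $M\to X$ on which $f$ lifts to the universal covering of $Y$, we have
$$\alpha_k\ge 2\max(1,|n-k|).$$
For every $n\ge1$ and $0\le k\le 2n$, equality holds in some example with $f=\mathrm{id}$.
\end{theo}

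When $f$ is the Albanese map and $\Gamma$ is abelian, this inequality implies that the unitary
characters with nonzero cohomology in degree $k$ form a set of real codimension at least $2|n-k|$.
Theorem \ref{B} can thus be read as a non-abelian generic vanishing theorem, in the sense of M.~Green
and R.~Lazarsfeld \cite{GL}.

The closest earlier result is due to Gromov \cite{Gr}: if $\beta$ is bounded, the Laplacian is
invertible outside degree $n$ (see \cite{CCL} for explicit constants). If $\beta$ has linear growth,
J.~Jost and K.~Zuo \cite{JZ} and J.~Cao and F.~Xavier \cite{CX} showed that $N_k(0)=0$ for $k\ne n$.
There is then no spectral gap in general, as tori show. Their argument, like its later extensions
\cite{CY,DW}, concerns harmonic forms only and gives no estimate on the spectrum near zero.

Our starting point is G.~Carron's form of that argument \cite[Lemme 3.1]{Ca}. A closed $L^2$ form is
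zero in reduced $L^2$-cohomology as soon as it has a primitive which is $L^2$ after division by
$\psi(d(o,\cdot))$, where $\int^\infty dr/\psi(r)=\infty$. Carron produces such primitives by a radial
homotopy formula. We show that on a K\"ahler manifold the divergence of this integral is a rate of
decay. If $\omega$ has a primitive growing like $\psi$, the heat kernel on $k$-forms is bounded by a
multiple of
$$\exp\Big(-\frac{|n-k|}2\int_1^t\frac{dr}{\psi(r)}\Big)$$
(Theorem \ref{decay}). In nonpositive curvature the homotopy formula gives $\psi(r)=r/2$, which is
exactly the constant needed for Theorem \ref{B}.

This estimate requires neither bounded curvature nor a compact quotient, so it also applies to open
varieties.

\begin{theo}\label{C}
Let $U$ be the complement of a simple normal crossing divisor $D$ in a compact complex manifold of
dimension $n$, and $M\to U$ a Galois covering with group $\Gamma$. Suppose that:
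\begin{itemize}
\item $U$ has a complete K\"ahler metric whose K\"ahler form has a primitive of at most linear growth
on $M$;
\item a small loop around each irreducible component of $D$ has infinite order in $\Gamma$.
\end{itemize}
Then all the Novikov--Shubin invariants of the covering are positive, and its $L^2$-Betti numbers vanish
outside degree $n$.
\end{theo}

Here the invariants are those of a finite complex homotopy equivalent to $U$. For a group, they are
those of a finite classifying space of a subgroup of finite index.

\begin{coro}\label{D}
All the Novikov--Shubin invariants are positive for:
\begin{itemize}
\item[i)] the universal covering of a smooth closed subvariety of $(\C^*)^N$, and of the complement of
any finite arrangement of hyperplanes in $\C^n$;
\item[ii)] the mapping class groups of closed or punctured surfaces of negative Euler characteristic;
\item[iii)] the arithmetic groups of automorphisms of bounded symmetric domains, and so for
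$\mathrm{Sp}_{2g}(\Z)$.
\end{itemize}
\end{coro}

The $L^2$-Betti numbers were already known in the main cases (see \cite{DJL} for arrangements and
\cite{Mc} for mapping class groups); the new point is positivity. We do not address rationality, nor
nonpositively curved manifolds without a K\"ahler structure. The exponents obtained in Theorem \ref{C}
are not claimed to be optimal.

\section{Spectral density and topology}

This section uses no complex geometry beyond the local shape of a divisor. Its purpose is to pass from
the decay of the heat kernel to the invariants $\alpha_k$. We first recall some standard facts from
\cite{GS,Ef,LL} and \cite[Chapter 2]{Lu}. Throughout, $C$ denotes a constant that may change from line
to line, and a space comes with a $\Gamma$-covering, not necessarily connected.

The function $N_k$ is defined for a compact manifold with boundary, using absolute boundary conditions,
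and for a finite complex, using the combinatorial Laplacian. Near zero it changes only by a dilation,
$$N_k(\lambda/C)\le N_k'(\lambda)\le N_k(C\lambda),$$
under a change of metric, under a homotopy equivalence, or on passing from forms to cochains. The
$\alpha_k$ are unchanged when $\Gamma$ is replaced by a subgroup of finite index.

In any degree $n$, the operator $d+d^*$ injects the spectral subspace for $(0,\lambda]$ into the sum of
those of degrees $n-1$ and $n+1$. Hence
\begin{equation}\label{middle}
N_n(\lambda)-N_n(0)\le N_{n-1}(\lambda)+N_{n+1}(\lambda).
\end{equation}
On a complete manifold $M$, let $h_k(t,x)$ be the trace at $(x,x)$ of the kernel of $e^{-t\Delta}$ on
$k$-forms. If $X=M/\Gamma$ is compact, the spectral theorem gives
\begin{equation}\label{cheb}
N_k(\lambda)\le e\int_X h_k(1/\lambda,x)\,dx .
\end{equation}
We need a substitute for \eqref{cheb} when the quotient is open.

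Call a finite complex \emph{negligible} if there is $\delta>0$ such that $N_k(\lambda)\le C\lambda^\delta$
for all $k$ and all $\lambda\le1$. Equivalently, it is $L^2$-acyclic and its invariants $\alpha_k$ are
positive. The additivity theorem of Lott and L\"uck (\cite{LL}, \cite[Theorem 2.20]{Lu}) implies the
following: in a short exact sequence of finite complexes of finitely generated Hilbert $\Gamma$-modules,
if two terms have this property, so does the third.

\begin{lem}\label{union}
A finite union of subcomplexes is negligible if all their nonempty intersections, including the
subcomplexes themselves, are negligible. A circle bundle over a finite simplicial complex is negligible
if its fibres have infinite order in $\Gamma$.
\end{lem}

\begin{proof}
The first assertion follows from the Mayer--Vietoris sequence, by induction on the number of
subcomplexes. A circle representing an element $g$ of infinite order has combinatorial Laplacian
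$2-g-g^{-1}$, so $N_k(\lambda)\le C\sqrt\lambda$. For the second assertion, cover the bundle by the
preimages of the closed simplices. Their nonempty intersections are homotopy equivalent to fibres.
\end{proof}

\begin{lem}\label{snc}
Let $U$ be the complement of a simple normal crossing divisor $D=\bigcup D_i$ in a compact complex
manifold. Suppose that a small loop around each $D_i$ has infinite order in $\Gamma$. Then $U$ retracts
by deformation onto a compact smooth domain $K$ whose boundary is negligible.
\end{lem}

\begin{proof}
The real oriented blow-up along $D$ is a compact manifold with corners whose interior is $U$, and the
covering extends to it. Its boundary is the union of the faces $\widehat D_i$ lying over the $D_i$.
Each $\widehat D_i$ is a circle bundle over the real oriented blow-up of $D_i$ along the other
components, and its fibres are homotopic to small loops around $D_i$. An intersection of faces including
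$\widehat D_i$ is the restriction of this bundle to a union of faces of its base. Applying Lemma
\ref{union} twice shows that the boundary is negligible. We obtain $K$ by pushing the boundary inwards
and rounding the corners.
\end{proof}

The next proposition says that a negligible boundary can be crossed at a polynomial cost. For
$L^2$-Betti numbers, comparisons of this kind go back to J.~Cheeger and M.~Gromov \cite{CG}.

\begin{prop}\label{core}
Let $M\to U$ be a Galois covering of a complete Riemannian manifold, and $K\subset U$ a compact smooth
domain with negligible boundary. Suppose that in some degree $k$, and for some $\gamma>0$,
$$\int_K h_k(t,x)\,dx\le Ct^{-\gamma}\qquad(t\ge1),$$
where $h_k$ is computed on $M$. Then the function $N_k$ of $K$ satisfies $N_k(\lambda)\le C\lambda^\eta$
for some $\eta>0$ and all small $\lambda$.
\end{prop}

\begin{proof}
Let $\widetilde K\subset M$ be the preimage of $K$, and $j:\Sigma\to\widetilde K$ the inclusion of its
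boundary. Fix $0<\lambda<\mu\le1$. Let $W$ be the spectral subspace for $[0,\lambda]$ of the absolute
Laplacian on $k$-forms of $\widetilde K$.

A form $v\in W$ is smooth, has zero normal component, and satisfies
$\|dv\|^2+\|d^*v\|^2\le\lambda\|v\|^2$. Moreover $dv$ lies in the same spectral subspace in degree
$k+1$. Elliptic estimates, which are uniform since $K$ is compact, show that $b=j^*v$ satisfies
$$\|b\|\le C\|v\|,\qquad \|db\|\le C\|dv\|\le C\sqrt\lambda\,\|v\| .$$
Let $W'\subset W$ be the submodule of forms $v$ such that $b$ is orthogonal to the spectral subspace of
$\Delta_\Sigma$ for $[0,\mu]$. As $\partial K$ is negligible,
\begin{equation}\label{codim}
N_k(\lambda)\le \dim_\Gamma W'+C\mu^\delta .
\end{equation}

We first modify $v\in W'$ so that its pull-back to $\Sigma$ vanishes. Put $c=d^*\Delta_\Sigma^{-1}b$ and
$b'=d^*\Delta_\Sigma^{-1}db$. Then $b=dc+b'$ and $db'=db$, with
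$$\|c\|\le\mu^{-1/2}\|b\|,\qquad\|dc\|\le\|b\|,\qquad\|b'\|\le\mu^{-1/2}\|db\| .$$
Let $E$ extend forms from $\Sigma$ to $\widetilde K$, by pulling back to an invariant collar and
multiplying by a fixed cut-off. Thus $j^*E\xi=\xi$, $\|E\xi\|\le C\|\xi\|$ and
$\|dE\xi\|\le C(\|\xi\|+\|d\xi\|)$. The form $v'=v-dEc-Eb'$ satisfies $j^*v'=0$. Using
$\langle dEc,v\rangle=\langle Ec,d^*v\rangle$, we find
\begin{equation}\label{vprime}
\begin{gathered}
\|v'\|\le C\mu^{-1/2}\|v\|,\qquad \|dv'\|\le C(\lambda/\mu)^{1/2}\|v\|,\\
\big|\langle v',v\rangle-\|v\|^2\big|\le C(\lambda/\mu)^{1/2}\|v\|^2 .
\end{gathered}
\end{equation}

Now extend $v$ and $v'$ by zero to $M$. Because of their boundary conditions, $v'$ lies in the domain of
$d$ and $v$ in that of $d^*$. On $M$, the operator $S=d^*\int_0^te^{-s\Delta}ds$ has norm at most
$\sqrt t$, and $1-e^{-t\Delta}=dS+Sd$ on the domain of $d$. Therefore
$$\langle v',v\rangle=\langle v',e^{-t\Delta}v\rangle+\langle Sv',d^*v\rangle+\langle Sdv',v\rangle .$$
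Take $t=\varepsilon\mu/\lambda$ and assume $t\ge1$. By \eqref{vprime}, the last two terms and the
difference $\langle v',v\rangle-\|v\|^2$ are bounded by $C\sqrt\varepsilon\,\|v\|^2$. Fixing
$\varepsilon$ small enough, we get $\frac12\|v\|^2\le\|v'\|\,\|e^{-t\Delta}v\|$, and so
$$\mu\|v\|^2\le C\|e^{-t\Delta}v\|^2\qquad(v\in W').$$
Taking traces gives
$$\mu\dim_\Gamma W'\le C\tr_\Gamma\big(\mathbf 1_{\widetilde K}\,e^{-2t\Delta}\,\mathbf 1_{\widetilde K}\big)
=C\int_Kh_k(2t,x)\,dx\le C(\lambda/\mu)^\gamma .$$
Finally choose $\mu=\lambda^\theta$ with $\theta=\gamma/(1+\gamma+\delta)$. Then $t\ge1$ for small
$\lambda$, and \eqref{codim} gives $N_k(\lambda)\le C\lambda^{\theta\delta}$.
\end{proof}

\section{Spectral density and parabolicity}

\subsection{A decay result}
From now on $(M,\omega)$ is a connected complete K\"ahler manifold of complex dimension $n$, and we write
$\mathcal D=d+d^*$. Primitives of $\omega$ are only assumed to be locally bounded, the equation
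$\omega=d\beta$ being understood in the sense of currents.

We begin with an uncertainty principle. It is a version of the estimate behind Gromov's theorem
\cite{Gr}, in which $|\beta|$ is kept under the integral and the constant is optimal.

\begin{lem}\label{heis}
Suppose that $\omega=d\beta$. If $v$ is a locally Lipschitz $k$-form such that $v$, $\mathcal Dv$ and
$|\beta|v$ are in $L^2$, then
$$|n-k|\,\|v\|^2\le 2\,\|\mathcal Dv\|\,\big\||\beta|v\big\| .$$
\end{lem}

\begin{proof}
By completeness we may cut off and then regularize $v$, so we assume it real, smooth and compactly
supported. Suppose first that $\beta$ is smooth. Let $L=\omega\wedge\cdot$ and $\Lambda=L^*$. For a
$1$-form $\xi$, let $e_\xi=\xi\wedge\cdot$ and $\iota_\xi=e_\xi^*$. Put $\beta'=\iota_\beta\omega$, so
that $|\beta'|=|\beta|$. With $d^c=i(\bar\partial-\partial)$, we have
$$L=de_\beta+e_\beta d,\qquad [d,\Lambda]=(d^c)^*,\qquad [e_\beta,\Lambda]=-\iota_{\beta'} .$$
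It follows that
$$[L,\Lambda]=(d^c)^*e_\beta+e_\beta(d^c)^*-d\,\iota_{\beta'}-\iota_{\beta'}d .$$
Since $[L,\Lambda]=k-n$ on $k$-forms, we obtain
\begin{equation}\label{comm}
\begin{split}
(k-n)\|v\|^2={}&\langle e_\beta v,d^cv\rangle+\langle\iota_\beta v,(d^c)^*v\rangle\\
&-\langle e_{\beta'}v,dv\rangle-\langle\iota_{\beta'}v,d^*v\rangle .
\end{split}
\end{equation}
For an arbitrary smooth $\beta$, the same computation identifies the right side with
$\langle[d\beta\wedge\cdot\,,\Lambda]v,v\rangle$. Both expressions are continuous in $\beta$ for the
topology of currents, so \eqref{comm} also holds for a locally bounded primitive.

Now $|e_\xi v|^2+|\iota_\xi v|^2=|\xi|^2|v|^2$. Also $d$ and $d^c$ have the same Laplacian, so that
$\|d^cv\|^2+\|(d^c)^*v\|^2=\|\mathcal Dv\|^2$. By the Cauchy--Schwarz inequality, each line on the right of
\eqref{comm} is at most $\|\mathcal Dv\|\,\||\beta|v\|$ in absolute value.
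\end{proof}

For a harmonic form one would now use Carron's cut-off functions. For a solution of the heat equation we
use instead a Gaussian weight that spreads with time. Such weights are those of M.~Gaffney and
E.~B.~Davies \cite{Da}. Reading a rate of decay from the resulting harmonic oscillator is a classical
device in Euclidean space \cite{EK}.

\begin{thm}\label{decay}
Let $\rho=c+d(o,\cdot)$ with $c\ge1$. Let $\psi:[1,\infty)\to(0,\infty)$ be continuous, with $\psi(r)/r$
nondecreasing and $\psi(r)=O(r^2)$. Suppose that $\omega=d\beta$ with $|\beta|\le\psi(\rho)$. Then for
every compact set $Q\subset M$ there is a constant $C$ such that
$$h_k(t,x)\le C\exp\Big(-\frac{|n-k|}2\int_1^t\frac{dr}{\psi(r)}\Big)\qquad(t\ge1,\ x\in Q).$$
\end{thm}

\begin{proof}
Put $m=|n-k|$ and $G(T)=\exp\big(\frac m2\int_1^T dr/\psi(r)\big)$. Since $\psi(r)\ge\psi(1)r$, the
function $G$ grows at most polynomially and $G(2T)\le CG(T)$.

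Let $Q'$ be a compact neighbourhood of $Q$, and $u_0$ a smooth $k$-form supported in a fixed compact
neighbourhood of $Q'$. Set $u=e^{-t\Delta}u_0$ and $T=t+1$. If $f(t,x)$ is bounded and Lipschitz, the form
$v=e^fu$ satisfies
$\langle\mathcal Du,\mathcal D(e^{2f}u)\rangle=\|\mathcal Dv\|^2-\||df|v\|^2$. Hence
\begin{equation}\label{energy}
\frac12\frac d{dt}\|v\|^2=-\|\mathcal Dv\|^2+\int_M\big(\partial_tf+|df|^2\big)|v|^2 .
\end{equation}
For $f=\min(\rho,R)^2/4T$ the last integrand is nonpositive. Letting $R\to\infty$ gives the
Gaffney--Davies estimate
\begin{equation}\label{gaffney}
\big\|e^{\rho^2/4T}u\big\|\le\big\|e^{\rho^2/4}u_0\big\|\le C\|u_0\| .
\end{equation}
The same argument applies to $\mathcal Du=e^{-t\Delta}\mathcal Du_0$.

We now take $f=\rho^2/8T$. By \eqref{gaffney} and its analogue for $\mathcal Du$, dominated convergence
allows us to remove the truncation in \eqref{energy} for this weight, and Lemma \ref{heis} applies to
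$v=e^fu$. We have
$$\partial_tf+|df|^2\le-\frac{\rho^2}{16T^2}.$$
For every $s>0$, Lemma \ref{heis} gives
$$\|\mathcal Dv\|^2\ge sm\|v\|^2-s^2\big\||\beta|v\big\|^2 .$$
Choose $s=1/(4\psi(T))$. Where $\rho\le T$ we have $|\beta|\le\rho\,\psi(T)/T$, that is,
$s^2|\beta|^2\le\rho^2/16T^2$. So \eqref{energy} becomes
$$\frac d{dt}\|v\|^2\le-\frac m{2\psi(T)}\|v\|^2+C\int_{\{\rho>T\}}\rho^4|v|^2 .$$
Where $\rho>T$ we have $\rho^4e^{-\rho^2/4T}\le\rho^4e^{-\rho/4}\le Ce^{-T/8}$. By \eqref{gaffney}, the
last integral is therefore at most $Ce^{-T/8}\|u_0\|^2$. Consequently
$$\frac d{dt}\big(G(T)\|v\|^2\big)\le CG(T)e^{-T/8}\|u_0\|^2,$$
and the right side is integrable in time. Since $|u|\le|v|$, we conclude by density that the operator
norms satisfy
\begin{equation}\label{opnorm}
\big\|\mathbf 1_{Q'}e^{-t\Delta}\big\|^2=\big\|e^{-t\Delta}\mathbf 1_{Q'}\big\|^2\le \frac C{G(t+1)} .
\end{equation}

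It remains to pass to the kernel. For $x\in Q$, interior elliptic regularity gives
$|w(x)|\le C\sum_{j=0}^{n}\|\Delta^jw\|_{L^2(Q')}$ for every smooth form $w$. Apply this to
$w=e^{-(t+1)\Delta}\phi$ with $\phi\in L^2$. The operators $\Delta^je^{-\Delta}$ are bounded, so
\eqref{opnorm} gives $|w(x)|^2\le C\|\phi\|^2/G(t+1)$. By duality and the semigroup property,
$h_k(2(t+1),x)\le C/G(t+1)$. The theorem follows from $G(2T)\le CG(T)$.
\end{proof}

\begin{rem}
For $k\neq n$, the bound tends to zero exactly when $\int^\infty dr/\psi(r)=\infty$. This is the
parabolicity condition of \cite{Ca}, and the limit $t\to\infty$ recovers the vanishing of $L^2$ harmonic
$k$-forms. For $\psi(r)=ar$ we get
\begin{equation}\label{power}
h_k(t,x)\le C\,t^{-|n-k|/2a},
\end{equation}
and for $\psi(r)=r\log(er)$ we get $h_k(t,x)\le C(\log et)^{-|n-k|/2}$.
\end{rem}

\subsection{End of the proofs of Theorems \ref{A} and \ref{B}}
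Under the hypothesis of Theorem \ref{A}, the estimate \eqref{power} holds with $c=\max(1,b/a)$ and with
$Q$ a compact set mapping onto $X$. By \eqref{cheb}, we get $N_k(\lambda)\le C\lambda^{|n-k|/2a}$ for
$k\ne n$ and $\lambda\le1$. The middle degree follows from \eqref{middle}. This proves the inequality of
Theorem \ref{A}.

Its last assertion is contained in the next lemma. B.-L.~Chen and X.~Yang proved it under a radial form
of the isoperimetric inequality, which covers CAT(0) and automatic groups \cite{CY}. We include a short
argument for the form we need.

\begin{lem}
Let $M$ be the universal covering of a compact K\"ahler manifold $X$. If $\omega$ is exact on $M$ and
$\pi_1(X)$ has at most quadratic Dehn function, then $\omega$ has a primitive of at most linear growth.
\end{lem}

\begin{proof}
Write $\omega=d\beta_0$ with $\beta_0$ smooth, and $\rho=1+d(o,\cdot)$. By the filling theorem \cite{Br},
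a loop of length $\ell$ in $M$ bounds a disc of area at most $C(1+\ell)^2$. The integral of $\beta_0$
over the loop therefore satisfies the same bound.

For each $x$ fix a minimizing geodesic $\sigma_x$ from $o$ to $x$. Let $\gamma$ be any piecewise smooth
path from $o$ to $x$. Cut it into successive arcs $\gamma_i$, from $x_i$ to $x_{i+1}$, of length
$\rho(x_i)/2$, the last one being possibly shorter. The loop formed by $\sigma_{x_i}$, $\gamma_i$ and
$\sigma_{x_{i+1}}$ has length at most $3\rho(x_i)$. For a full arc,
$\int_{\gamma_i}\rho\,ds\ge\rho(x_i)^2/4$, and for the last arc $\rho(x_i)\le2\rho(x)$. Summing, we find a
constant $A$ such that
$$\Big|\int_\gamma\beta_0-\int_{\sigma_x}\beta_0\Big|\le A\int_\gamma\rho\,ds+C\rho(x)^2 .$$
Hence the function
$$\varphi(x)=\inf_\gamma\Big(\int_\gamma\beta_0+A\int_\gamma\rho\,ds\Big)$$
is finite. For any path $\sigma$ from $x$ to $y$, concatenation gives
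$\varphi(y)-\varphi(x)\le\int_\sigma\beta_0+A\int_\sigma\rho\,ds$. So $\varphi$ is locally Lipschitz, and
the primitive $\beta=\beta_0-d\varphi$ satisfies $|\beta|\le A\rho$ almost everywhere.
\end{proof}

For Theorem \ref{B} the value of the constant matters. We use the radial homotopy formula, as in
\cite{CX,JZ,Ca}.

\begin{lem}\label{radial}
On a complete simply connected K\"ahler manifold of nonpositive sectional curvature, the K\"ahler form has
a primitive $\beta$ with $|\beta|\le\frac12d(o,\cdot)$, for any given point $o$.
\end{lem}

\begin{proof}
Put $\Phi_\tau(y)=\exp_o(\tau\exp_o^{-1}y)$. A primitive is given by
$$\beta_y(\xi)=\int_0^1\omega\big(\partial_\tau\Phi_\tau(y),d\Phi_\tau(\xi)\big)\,d\tau .$$
We have $|\partial_\tau\Phi_\tau(y)|=d(o,y)$. The Jacobi field $d\Phi_\tau(\xi)$ vanishes at $\tau=0$ and
its norm is convex, so $|d\Phi_\tau(\xi)|\le\tau|\xi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
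We use the theorem of J.-P.~Demailly and M.~P\u aun \cite{DP}: the K\"ahler cone of $X$ is a connected
component of the set of real $(1,1)$-classes having positive top self-intersection on every irreducible
subvariety. The form $f^*\omega_Y$ is semipositive and $f$ has finite fibres. So the half-line
$[f^*\omega_Y]+t[\omega_X]$, $t\ge0$, lies in this set, and there is a K\"ahler form
$\omega_1=f^*\omega_Y+d\xi$ on $X$.

For $0<\varepsilon<1$, equip $X$ with the K\"ahler form
$$\omega=(1-\varepsilon)f^*\omega_Y+\varepsilon\omega_1=f^*\omega_Y+\varepsilon\,d\xi .$$
The lift $F$ of $f$ to $M$ is $\kappa$-Lipschitz, with $\kappa^2=1/(1-\varepsilon)$. Let $\beta_Y$ be the
primitive of Lemma \ref{radial} centred at $F(o)$. Then $\beta=F^*\beta_Y+\varepsilon\xi$ is a primitive
of $\omega$ on $M$, and
$$|\beta|\le\tfrac12\kappa^2\,d(o,\cdot)+C .$$
Theorem \ref{A} gives $\alpha_k\ge2(1-\varepsilon)\max(1,|n-k|)$. As $\alpha_k$ does not depend on the
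metric, we may let $\varepsilon\to0$.

For the equality cases, let $m=\max(1,|n-k|)$. Take for $X$ the product of a flat complex torus of
dimension $m$ with $n-m$ hyperbolic curves, and for $M$ its universal covering. On the hyperbolic plane,
zero is isolated from the rest of the spectrum in every degree, and $L^2$ harmonic forms exist exactly in
degree $1$. So for small $\lambda$, the function $N_k$ of $X$ is a positive multiple of the function
$N_{k-n+m}$ of the torus, which is a positive multiple of $\lambda^m$. Thus $\alpha_k=2m$.
\end{proof}

\subsection{Spectral density and ends of quasi-projective type}
We can now prove Theorem \ref{C}. Let $K\subset U$ be the domain given by Lemma \ref{snc}. The first
hypothesis allows us to apply \eqref{power} on $M$, for some $a>0$, with $Q$ a compact set mapping onto
$K$. The function $h_k(t,\cdot)$ is $\Gamma$-invariant, so for $k\ne n$ the hypothesis of Proposition
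\ref{core} holds with $\gamma=|n-k|/2a$.

The function $N_k$ of $K$ therefore satisfies $N_k(\lambda)\le C\lambda^\eta$ for $k\ne n$. In particular
$N_k(0)=0$ and $\alpha_k>0$. In degree $n$ we conclude with \eqref{middle}. Since $K$ is a deformation
retract of $U$, the theorem is proved. \qed

\subsection{Applications}
We first prove Corollary \ref{D}. In each case we choose, by Hironaka's theorem, a smooth compactification
of $U$ whose boundary $D$ has simple normal crossings, and we check the two hypotheses of Theorem \ref{C}
for the universal covering $M$.

\begin{itemize}
\item Let $U\subset(\C^*)^N$ be a smooth closed subvariety. The flat invariant metric of $(\C^*)^N$
induces a complete metric on $U$. The logarithm immerses $M$ isometrically and holomorphically in $\C^N$,
so Lemma \ref{radial} provides the primitive. Since $U$ is closed, along each component of $D$ some
coordinate $z_j$ has a zero or a pole. Then $dz_j/z_j$ has a nonzero period on a small loop around this
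component, and the loop has infinite order.

The complement of an arrangement is the product of a vector space with the complement of an essential
arrangement. The latter is embedded in $(\C^*)^N$ as a closed subvariety by the equations of its
hyperplanes.

\item Let $\Gamma$ be a torsion-free subgroup of finite index in a mapping class group, and $M$ the
Teichm\"uller space. Then $U=M/\Gamma$ is smooth, quasi-projective and aspherical. C.~McMullen constructed
on it a complete K\"ahler metric whose K\"ahler form has a bounded primitive on $M$ \cite{Mc}. By a theorem
of S.~Krushkal \cite{Kr}, $M$ is hyperconvex: it carries a plurisubharmonic function $\varphi<0$ whose
sublevel sets $\{\varphi\le-\varepsilon\}$ are compact.

Suppose that a small loop around a component of $D$ had finite order. It would then be trivial, and a
punctured disc transverse to this component would lift to $M$. On this punctured disc $\varphi$ is
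subharmonic and negative, so it extends across the puncture. By the maximum principle it is at most some
$-\varepsilon<0$ near the puncture. The punctured disc would thus stay in a compact subset of $U$ near its
centre, which is absurd.

\item Let $\Gamma$ be a torsion-free arithmetic group acting on a bounded symmetric domain $M$. The
quotient is quasi-projective \cite{BB}. The Bergman metric is complete and nonpositively curved, so Lemma
\ref{radial} applies. The domain $M$ is bounded and convex in its Harish-Chandra realization, hence
hyperconvex, and the preceding argument shows that the small loops have infinite order.
\end{itemize}

Theorem \ref{decay} and Lemma \ref{radial} also give a statement that involves no group action.

\begin{cor}\label{sub}
Let $M$ be a complete immersed complex submanifold, of dimension $n$, of a complete simply connected
K\"ahler manifold of nonpositive sectional curvature. Then, locally uniformly in $x$,
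$$h_k(t,x)=O\big(t^{-|n-k|}\big)\qquad(t\to\infty).$$
\end{cor}

Finally, this bound controls the Betti numbers of finite coverings.

\begin{cor}
Let $X$ be a compact complex submanifold, of dimension $n$, of a complete K\"ahler manifold of nonpositive
sectional curvature. There is a constant $C$ with the following property. If $X'\to X$ is a covering of
degree $q$ in which every loop of length at most $R$ is contractible, with $R\ge1$, then
$$b_k(X')\le C\,q\,R^{-2|n-k|}.$$
\end{cor}

\begin{proof}
We use the standard finite propagation argument. Let $g\ge0$ be an even Schwartz function with $g(0)=1$
and Fourier transform supported in $[-1,1]$. The kernel of $g(R\sqrt\Delta)$ vanishes at distance greater
than $R$ from the diagonal. Its values on the diagonal are therefore the same on $X'$ and on the universal
covering, and
$$b_k(X')\le q\int g\big(R\sqrt\lambda\big)\,dN_k(\lambda).$$
By Corollary \ref{sub} and \eqref{cheb}, we have $N_k(\lambda)\le C\lambda^{|n-k|}$ for $\lambda\le1$.
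Since $N_k$ grows polynomially at infinity, the integral is $O(R^{-2|n-k|})$.
\end{proof}

\end{document}
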